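\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\Ac}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{Th}{Theorem}[chapter]
\newtheorem{Lemma}{Lemma}[chapter]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Coro}[Lemma]{Corollary}

\begin{document}

\begin{center}
{\LARGE On the Shortest Path Problem for the\\[2mm] Two-dimensional Incompressible Euler Equation}

\vspace{1cm}
Claude. Autonomous unpublished manuscript

\vspace{2cm}
\textbf{Abstract}
\end{center}

We prove that the shortest path problem for an ideal fluid on the flat two-dimensional torus has a solution with velocity of bounded variation, for every smooth target isotopic to the identity. More precisely, every minimizing sequence of smooth paths has a subsequence whose velocities converge strongly in $L^2$. The limit is a weak solution of the Euler equation with constant energy, it lies in $L^2_tBV_x$, and its vorticity is a measure of uniformly bounded mass. Its flow consists of measure-preserving bijections and reaches the target with the least action. The main step is an estimate of the least action in terms of Hofer's metric.

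\tableofcontents

\chapter{Introduction}

The motion of an ideal incompressible fluid on $\T^2=\R^2/\Z^2$ is governed by the Euler equation
\begin{equation}\label{E}
 \partial_t u+\operatorname{div}(u\otimes u)=-\nabla p,\qquad \operatorname{div}u=0,
\end{equation}
for the velocity $u$ and the pressure $p$. The position $\varphi_t(x)$ of the particle with label $x$ is determined by
\begin{equation}\label{flow}
 \partial_t\varphi_t=u(t)\circ\varphi_t,\qquad \varphi_0=\id .
\end{equation}
By a \emph{path} we mean a smooth family $(\varphi_t)_{0\le t\le1}$ of area-preserving diffeomorphisms. Let $\mathcal D_\mu(\T^2)$ be the group of endpoints of paths starting at $\id$. According to Arnold \cite{arnold}, the solutions of \eqref{E} correspond to the geodesics of this group, that is, to the critical points of the action
\[
 \Ac[\varphi]=\int_0^1\|\partial_t\varphi_t\|_{L^2}^2\,dt=\int_0^1\|u(t)\|_{L^2}^2\,dt .
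\]
For $\eta\in\mathcal D_\mu(\T^2)$ put
\[
 E(\eta)=\inf\big\{\Ac[\varphi]\;\big|\;\varphi\text{ is a path from }\id\text{ to }\eta\big\}.
\]
The \emph{shortest path problem} asks for a fluid motion which carries $\id$ to $\eta$ and has action $E(\eta)$.

Let us recall what is known. Ebin and Marsden \cite{ebin} constructed geodesics to all targets close to $\id$ in a high Sobolev norm, and these geodesics are minimizing (Brenier \cite{brenier}; for the torus see Drivas, Heslin and Misio\l ek \cite{dhm}). For distant targets the difficulty is that the action controls no spatial derivative. In dimension three compactness does fail: Shnirelman \cite{sh85} found targets in the cube without a shortest path, and the limits of minimizing sequences are Brenier's generalized flows \cite{brenier,sh94}. In a generalized flow a particle may split, and several velocities may occur at one point. In dimension two Brenier's relaxation does not even give the right infimum, because it forgets how the trajectories are braided \cite{sh94}. The two-dimensional problem is listed by Khesin, Misio\l ek and Shnirelman \cite[\S5.2]{kms}, and for the flat torus in \cite{dhm}.

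Our main result says that on $\T^2$ minimizing sequences are always compact and that particles do not split.

\begin{Th}\label{th_main}
Let $\eta\in\mathcal D_\mu(\T^2)$, and let $\varphi^n$ be any paths from $\id$ to $\eta$ with $\Ac[\varphi^n]\to E(\eta)$. Along a subsequence, their velocities converge strongly in $L^2((0,1)\times\T^2)$ to a vector field $u$ with the following properties.
\begin{itemize}
\item[(i)] $u$ solves \eqref{E} in the sense of distributions, and $\|u(t)\|_{L^2}^2=E(\eta)$ for almost every $t$.
\item[(ii)] $u\in L^2(0,1;BV(\T^2))$. If $\|\cdot\|_{\mathcal M}$ is the total mass of a measure, then
\[
 \operatorname*{ess\,sup}_{0<t<1}\|\operatorname{curl}u(t)\|_{\mathcal M}+\int_0^1\|Du(t)\|_{\mathcal M}^2\,dt\le C,
\]
where $C$ depends only on $\eta$.
\item[(iii)] $u$ has a unique measure-preserving flow $\varphi_t$. Each $\varphi_t$ is a bijection up to null sets, and $\varphi^n_t\to\varphi_t$ in measure, uniformly in $t$. In particular
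\[
 \varphi_1=\eta\ \text{ almost everywhere},\qquad \Ac[\varphi]=E(\eta).
\]
\end{itemize}
\end{Th}

There is no smallness condition on $\eta$. The theorem solves the problem in the class $BV$, which allows vortex sheets. The formulation in \cite{kms,dhm} asks for a path of Sobolev diffeomorphisms, and we do not claim that the path we find is that regular. Note also that minimality refers to the infimum over smooth paths. Arbitrary measurable flows may undo the braiding and be cheaper (cf.\ \cite{sz}).

Theorem \ref{th_main} rests on a second result. Let $\G$ be the subgroup of Hamiltonian diffeomorphisms, and let $\rho$ be Hofer's metric \cite{hofer}, in which the speed of a path is the supremum norm of its stream function. Both are defined in Section \ref{sec_groups}.

\begin{Th}\label{th_hofer}
For every $\eta\in\G$ there is a constant $C_\eta$ such that
\[
 E(\eta)\le E(\zeta)+C_\eta\,\rho(\eta,\zeta)\qquad\text{for all }\zeta\in\G .
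\]
In particular the $L^2$ distance from the identity is lower semicontinuous in Hofer's metric.
\end{Th}

Observe that $E$ involves the gradient of the stream function, whereas $\rho$ involves only its size.

We now describe the method. One step resembles an argument in the thesis of Inci \cite{inci}. There one perturbs a flow in Lagrangian coordinates, where the dependence on parameters is regular, and follows the effect through the conservation law for the vorticity, which is a composition with the flow map. Inci shows that this composition is nowhere locally uniformly continuous in Sobolev norms, and deduces the same for the solution map of \eqref{E}. A similar composition appears here: a change of the stream function at time $t$ reaches the endpoint of the path by composition with the flow (Lemma \ref{lemma_composition}). Along a minimizing sequence this gives no Sobolev estimate, but composition does preserve the supremum norm. Hence Theorem \ref{th_hofer} lets us exchange the endpoint constraint for a penalty in the supremum norm, and the dual bound is the bound on the mass of the vorticity.

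To prove Theorem \ref{th_hofer} we deform all the maps $\varphi_t$ simultaneously by moving their graphs by mean curvature. In Eulerian coordinates the stream function $h$ then satisfies $\partial_sh=a:D^2h$, where $a$ is a positive matrix of trace one. We have no further control of $a$. In dimension two, however, every such equation decreases the kinetic energy. It also decreases the penalized energy, and this gives the $BV$ bound.

\medskip
\noindent{\em Related work:}
The closest result we know is an announcement of Shnirelman \cite{sh04}. It states that two-dimensional minimizers in a class of continual braids have a single-valued velocity field, which is an $L^2$ weak solution of \eqref{E}. We are not aware of a published proof, and the announcement contains neither a bound on derivatives nor a flow map as in Theorem \ref{th_main}(ii),(iii). The exponential map of a closed surface is Fredholm \cite{emp}, and \cite{dhm} gives a metric criterion equivalent to the existence of classical minimizers. Schiffer and Zizza \cite{sz} reach arbitrary targets in the square by flows which are $BV$ locally in time, but these are not constructed as minimizers or as solutions of \eqref{E}.

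Several of our tools come from other work. The mean curvature flow of area-preserving maps is due to Wang \cite{wang} and Smoczyk \cite{smoczyk}. Alazard and Said \cite{as} found a monotonicity identity for the rotation angle of $D\varphi_t$ along solutions of \eqref{E}. It suggested Lemma \ref{lemma_deform}(i), which may be read as a version of their identity for arbitrary paths. Extracting estimates for minimizers from the dissipation along an auxiliary flow is the flow interchange technique of Matthes, McCann and Savar\'e \cite{mms}. The shrinking time interval in Section \ref{sec_smoothing} is modelled on proofs of the abstract Cauchy--Kovalevskaya theorem \cite{nishida}.

\medskip
\noindent{\em Outline:}
Chapter \ref{ch_euler} fixes the notation and treats the equation $\partial_sh=a:D^2h$. In Chapter \ref{ch_lagr} we introduce the deformation of paths and show that it regularizes perturbations which are small in Hofer's metric. Both theorems are proved in Chapter \ref{ch_appl}. Appendix \ref{app} shows that the deformation exists for all times.

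\chapter{Eulerian formulation}\label{ch_euler}

\section{Diffeomorphism groups}\label{sec_groups}

Let $J$ be the rotation by $\pi/2$ and $\nabla^\perp=J\nabla$. For matrices we write $a:N=\tr(a^\top N)$ and $|N|^2=N:N$. The norm of $L^p(\T^2)$ is $\|\cdot\|_p$. Functions on $\T^2$ are identified with periodic functions, and paths starting at $\id$ are lifted to $\R^2$.

Let $\G$ be the group of time-one maps $\R^2\to\R^2$ of \eqref{flow} with $u=\nabla^\perp h$, where $h\in C^\infty([0,1]\times\T^2)$. Along any path
\begin{equation}\label{mean}
 \frac{d}{dt}\int_{\T^2}(\varphi_t-\id)\,dx=\int_{\T^2}u(t)\,dy .
\end{equation}
So the elements of $\G$ have mean displacement zero, and every path in $\G$ has a velocity of the form $\nabla^\perp h$ with $h$ periodic. We call $h$ its \emph{stream function}. It is determined up to a function of $t$. For $\eta,\zeta\in\G$ set
\[
 \rho(\eta,\zeta)=\inf\int_0^1\|k(\tau)\|_\infty\,d\tau,
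\]
where $k$ runs through the stream functions of paths in $\G$ from $\eta$ to $\zeta$. Up to normalization this is Hofer's metric. We only need that $\rho$ is symmetric and satisfies the triangle inequality.

Given any path $\varphi$ starting at $\id$, let $m(t)$ be the mean displacement of $\varphi_t$. By \eqref{mean}, $\psi_t=\varphi_t-m(t)$ is a path in $\G$, and
\begin{equation}\label{splitting}
 \Ac[\varphi]=\Ac[\psi]+\int_0^1|\dot m|^2\,dt .
\end{equation}
The endpoint $\psi_1$ depends only on the diffeomorphism of $\T^2$ induced by $\varphi_1$. Consequently, for $\eta\in\G$ the infimum $E(\eta)$ may be taken over paths in $\G$. By reparametrization, $E(\eta)^{1/2}$ is the infimum of the lengths $\int_0^1\|u(t)\|_2\,dt$.

\begin{Lemma}\label{lemma_two}
Let $\varphi(s,t)$ be a smooth family in $\G$ with $\partial_t\varphi=(\nabla^\perp h)\circ\varphi$ and $\partial_s\varphi=(\nabla^\perp k)\circ\varphi$. Then, up to a function of $(s,t)$ alone,
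\[
 (\partial_sh)\circ\varphi=\partial_t(k\circ\varphi).
\]
\end{Lemma}

\begin{proof}
Put $u=\nabla^\perp h$ and $v=\nabla^\perp k$. Equality of the mixed derivatives of $\varphi$ gives
\[
 \partial_su=\partial_tv+(u\cdot\nabla)v-(v\cdot\nabla)u=\nabla^\perp(\partial_tk+u\cdot\nabla k).\qedhere
\]
\end{proof}

\begin{Lemma}\label{lemma_composition}
If the smooth stream functions $h$ and $f$ generate paths from $\id$ to $\eta$ and to $\zeta$ respectively, then $\rho(\eta,\zeta)\le\int_0^1\|f(t)-h(t)\|_\infty\,dt$.
\end{Lemma}

\begin{proof}
Let $\varphi(s,\cdot)$ be the path generated by $h+s(f-h)$. By Lemma \ref{lemma_two}, the path $s\mapsto\varphi(s,1)$ from $\eta$ to $\zeta$ has the stream function
\[
 k(s)=\int_0^1\big(f(t)-h(t)\big)\circ\varphi(s,t)\circ\varphi(s,1)^{-1}\,dt .\qedhere
\]
\end{proof}

\section{Diffusions of trace one}

In this section $h^s$, $s\ge0$, is a smooth solution on $\T^2$ of
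\begin{equation}\label{diffusion}
 \partial_sh=a:D^2h,\qquad a=a^\top>0,\quad \tr a=1,
\end{equation}
with a smooth coefficient $a=a(s,y)$. None of the constants will depend on $a$.

\begin{Lemma}\label{lemma_matrix}
For every symmetric $2\times2$ matrix $N$,
\begin{equation}\label{pointwise}
 (a:N)^2\le a:N^2,\qquad |N|\le|\tr N|+2(a:N^2)^{1/2}.
\end{equation}
For every $f\in H^2(\T^2)$,
\begin{equation}\label{bernstein}
 \int_{\T^2}\Delta f\;a:D^2f=\int_{\T^2}a:(D^2f)^2 .
\end{equation}
Moreover
\begin{equation}\label{basic}
 \|h^s\|_\infty\le\|h^0\|_\infty,\qquad \|h^s-h^0\|_2^2\le\frac s2\|\nabla h^0\|_2^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\lambda_1,\lambda_2$ be the eigenvalues of $N$, with $|\lambda_1|\le|\lambda_2|$. Then $a:N$ is a convex combination of the $\lambda_i$, and $a:N^2$ is the same combination of the $\lambda_i^2$. This gives the first inequality and $\lambda_1^2\le a:N^2$. The second follows from $|\lambda_2|\le|\tr N|+|\lambda_1|$.

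Identity \eqref{bernstein} is Bernstein's classical observation. The Cayley--Hamilton theorem gives $(\tr N)\,a:N=a:N^2+\det N$, and $\int\det D^2f=0$.

The first bound in \eqref{basic} is the maximum principle. By \eqref{bernstein} and \eqref{pointwise},
\[
 \frac{d}{ds}\|\nabla h\|_2^2=-2\int a:(D^2h)^2\le-2\|\partial_sh\|_2^2 .
\]
The second bound follows by the Cauchy--Schwarz inequality in $s$.
\end{proof}

By \eqref{pointwise}, a bound for the dissipation \eqref{bernstein} together with an $L^1$ bound for the Laplacian controls the whole Hessian in $L^1$. The next lemma provides a function for which both are available. Fix $\Lambda>0$ and define the \emph{penalized energy}
\begin{equation}\label{penalized}
 \En(h)=\min_{f\in H^1\cap L^\infty}\Big(\|\nabla f\|_2^2+2\Lambda\|f-h\|_\infty\Big).
\end{equation}
Clearly $\En(h)\le\|\nabla h\|_2^2$ and $|\En(h)-\En(h')|\le2\Lambda\|h-h'\|_\infty$.

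\begin{Lemma}\label{lemma_penalized}
For smooth $h$ the minimum \eqref{penalized} is attained at a unique $f$. This function lies in $H^2$, depends on $h\in C^\infty$ continuously in the weak topology of $H^2$, and satisfies $\|\Delta f\|_1\le\Lambda$. If $f^s$ is the minimizer for $h^s$, then
\begin{equation}\label{penalized_decay}
 \En(h^s)+2\int_0^s\!\int_{\T^2}a:(D^2f^{s'})^2\,dy\,ds'\le\En(h^0).
\end{equation}
\end{Lemma}

\begin{proof}
A minimizer exists by the direct method. Strict convexity determines $\nabla f$, and exactly one additive constant minimizes $\|f-h\|_\infty$. Comparing $f$ with $f\pm\varepsilon k$ gives $|\int\nabla f\cdot\nabla k|\le\Lambda\|k\|_\infty$ for smooth $k$. Thus $\Delta f$ has mass at most $\Lambda$.

Put $v=f-h$ and $\sigma=\|v\|_\infty$. We claim that $\|\Delta f\|_2\le\|\Delta h\|_2$ and
\begin{equation}\label{contact}
 \Delta f\;D^2h=\Delta f\;D^2f\quad\text{almost everywhere.}
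\end{equation}
This is trivial if $\sigma=0$. Otherwise $v$ solves the double obstacle problem of minimizing $\|\nabla(h+v)\|_2$ subject to $|v|\le\sigma$. The bound on $\Delta f$ is the usual one for this problem (cf.\ \cite{ks}): in the approximating equations
\[
 \Delta(h+v_j)=\beta_j(v_j),\qquad \beta_j(v)=j\,\operatorname{sign}(v)\,(|v|-\sigma)_+,
\]
multiplication by $\beta_j(v_j)$ gives $\|\beta_j(v_j)\|_2\le\|\Delta h\|_2$. So $f\in H^2\subset C^0$. On the open set $\{|v|<\sigma\}$ we have $\Delta f=0$. On the level sets $\{v=\pm\sigma\}$ we have $\nabla v=0$, and hence $D^2v=0$, almost everywhere. This proves \eqref{contact}. The continuous dependence follows from the $H^2$ bound and uniqueness.

For smooth $k$, use $f+k$ as a competitor for $h+k$. This gives
\[
 \En(h+k)\le\En(h)-2\int k\,\Delta f+\|\nabla k\|_2^2 .
\]
The function $s\mapsto\En(h^s)$ is locally Lipschitz. Wherever it is differentiable we therefore obtain, by \eqref{contact} and \eqref{bernstein},
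\[
 \frac{d}{ds}\En(h^s)\le-2\int\Delta f^s\;a:D^2h^s=-2\int\Delta f^s\;a:D^2f^s=-2\int a:(D^2f^s)^2 .\qedhere
\]
\end{proof}

The last lemma of this section will exclude a loss of energy to high frequencies. Fourier coefficients are indexed by $\xi\in2\pi\Z^2$. Let $P_r$ be the projection onto the frequencies $|\xi|\le1/r$, and let $w(x)=\min(x,x^{-1/2})$.

\begin{Lemma}\label{lemma_frequency}
There is an absolute constant $C$ such that for $0<r\le1$
\[
 \|h^{r^2}-P_rh^0\|_\infty^2\le C\sum_\xi w(r|\xi|)\,|\xi|^2\,|\widehat{h^0}(\xi)|^2 .
\]
\end{Lemma}

\begin{proof}
As \eqref{diffusion} is linear, we may treat the data $P_rh^0$ and $q=h^0-P_rh^0$ separately. By the maximum principle, at time $r^2$ the solution with datum $P_rh^0$ differs from its datum by at most
\[
 r^2\|D^2P_rh^0\|_\infty\le r^2\sum_{|\xi|\le1/r}|\xi|^2|\widehat{h^0}|\le C\Big(\sum_{|\xi|\le1/r}r|\xi|^3|\widehat{h^0}|^2\Big)^{1/2}.
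\]

Now fix a point of $\T^2$. Again by the maximum principle, there is a probability measure $\mu$ such that the value of any solution at this point and at time $r^2$ is the $\mu$-integral of its datum. Consider
\[
 \Gamma_T(y)=\sum_{j\in\Z^2}e^{-|y-j|^2/4T}=4\pi T\sum_\xi e^{-T|\xi|^2}e^{i\xi\cdot y}.
\]
Since $\tr a=1$, and hence $a\le I$, the function $G=T^{-1/2}e^{-|y|^2/4T}$ satisfies
\[
 \partial_TG-a:D^2G=\frac{|y|^2-ay\cdot y}{4T^2}\,G\ge0 .
\]
So every translate of $(T+s)^{-1/2}\Gamma_{T+s}$ is a supersolution of \eqref{diffusion}. Taking $T=R^{-2}$ with $R\ge1/r$, we get for all $y'$
\[
 \int\Gamma_T(y-y')\,d\mu(y)\le\Big(\frac{T}{T+r^2}\Big)^{1/2}\max\Gamma_{T+r^2}\le\frac{C}{Rr}.
\]
Integration against $d\mu(y')$ yields $\sum_{|\xi|\le R}|\hat\mu|^2\le CR/r$. Summing over dyadic shells, we find $\sum_{|\xi|>1/r}r^{1/2}|\xi|^{-3/2}|\hat\mu|^2\le C$. By the Cauchy--Schwarz inequality,
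\[
 \Big|\int q\,d\mu\Big|^2\le C\sum_{|\xi|>1/r}(r|\xi|)^{-1/2}|\xi|^2|\widehat{h^0}|^2 .\qedhere
\]
\end{proof}

\chapter{Lagrangian formulation}\label{ch_lagr}

\section{A parabolic flow on $\G$}

For $F\in SL_2(\R)$ define $\nu(F)$ and $\theta(F)$ by
\[
 \nu e^{i\theta}=F_{11}+F_{22}+i(F_{21}-F_{12}).
\]
Then $\theta$ is the angle of the rotation in the polar decomposition of $F$, and $\nu=\lambda+\lambda^{-1}\ge2$ is the sum of the singular values. Since $\varphi\in\G$ is isotopic to $\id$, the angle $\theta(D\varphi)$ has a periodic real-valued branch. In families we choose the branch continuously.

\begin{Lemma}\label{lemma_angle}
Let $N$ be symmetric. The derivatives of $\theta$ and $\nu$ at $F$ in the direction $JNF$ are $a(F):N$ and $e(F):N$, where $a(F)=FF^\top(I+FF^\top)^{-1}$, the matrix $e(F)$ is symmetric, and
\[
 \tr a=1,\qquad a\ge\nu^{-2}I,\qquad \tr e=0,\qquad |e|\le\nu .
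\]
\end{Lemma}

\begin{proof}
The statement is invariant under conjugation and right multiplication by rotations. So we may assume $F=\operatorname{diag}(\lambda,\lambda^{-1})$, and then $a=F/\nu$. The derivative of $\nu e^{i\theta}$ is
\[
 -(\lambda-\lambda^{-1})N_{12}+i(\lambda N_{11}+\lambda^{-1}N_{22}).
\]
Its real part is the derivative of $\nu$, and its imaginary part is $\nu$ times that of $\theta$.
\end{proof}

Given $M\ge2$, put $\delta_M=1/(64M^2)$ and fix a smooth $b:\R\to[0,1]$ with
\[
 b=1\text{ on }(-\infty,M],\qquad b=0\text{ on }[2M,\infty),\qquad |b'|\le2/M .
\]
For a smooth \emph{control} $g(s,x)$ with $|g|\le\delta_M$ we consider the equation
\begin{equation}\label{parabolic}
 \partial_s\varphi=\big(\nabla^\perp(\Theta\circ\varphi^{-1})\big)\circ\varphi,\qquad
 \Theta=\theta(D\varphi)+g\,b\big(\nu(D\varphi)\big).
\end{equation}
The control acts only where $\varphi$ is moderately stretched. By Lemma \ref{lemma_angle},
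\begin{equation}\label{small_control}
 a\ge\frac{1}{4M^2}I\quad\text{and}\quad|g\,b'e|\le\frac1{16M^2}\qquad\text{where }\nu\le2M .
\end{equation}

\begin{Prop}\label{prop_global}
Let $g\in C^\infty([0,T]\times\T^2)$ with $|g|\le\delta_M$. For every initial value in $\G$, equation \eqref{parabolic} has a unique smooth solution $[0,T]\to\G$. If $g$ and the initial value depend smoothly on a parameter, then so does the solution.
\end{Prop}

For $g=0$ this is contained in \cite{wang}. The general case is proved in Appendix \ref{app}. We write $S_s\varphi$ for the solution with $g=0$ and initial value $\varphi$. Note that $S_s\id=\id$.

\begin{Lemma}\label{lemma_deform}
Let $\varphi_t$ be a path in $\G$ with stream function $h$.
\begin{itemize}
\item[(i)] The path $t\mapsto S_s\varphi_t$ has a stream function $h^s$ such that $h^0=h$ and, for each $t$, $h^s(t)$ solves an equation of the form \eqref{diffusion}.
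\item[(ii)] Let $\varphi^s_t$ solve \eqref{parabolic} with initial value $\varphi_t$ and control $t\,g(s,x)$, where $|g|\le\delta_M$. Then $\Ac[\varphi^s]\le\Ac[\varphi]+s$.
\end{itemize}
\end{Lemma}

\begin{proof}
Consider the family in (ii), with stream functions $h^s$, and put $N=D^2h^s$. We have $\partial_tD\varphi=J(N\circ\varphi)D\varphi$. Lemmas \ref{lemma_two} and \ref{lemma_angle} show that, for a suitable choice of the additive constants,
\[
 \partial_sh=a:N+t\,g\,b'\,e:N+g\,b .
\]
Here all coefficients are evaluated at the label $x=(\varphi_t^s)^{-1}(y)$. For $g=0$ this is (i). In general \eqref{bernstein} gives
\[
 \frac12\frac{d}{ds}\|\nabla h\|_2^2=\int\Big(-a:N^2-(\tr N)\,(t\,g\,b'\,e:N+g\,b)\Big).
\]
Where $\nu>2M$ the integrand is nonpositive. Elsewhere, by \eqref{small_control}, it is at most
\[
 -\frac{|N|^2}{4M^2}+\sqrt2\,|N|\Big(\frac{|N|}{16M^2}+\delta_M\Big)\le-\frac{|N|^2}{8M^2}+\sqrt2\,\delta_M|N|\le4M^2\delta_M^2\le\frac12 .
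\]
Integration in $s$ and $t$ gives (ii).
\end{proof}

\section{Small perturbations in Hofer's metric}\label{sec_smoothing}

A map at Hofer distance $\varepsilon$ from $\eta$ can have arbitrarily large derivatives. Our aim here is to show that $S_s$ brings its first derivative under control in a time of order $\varepsilon$.

\begin{Prop}\label{prop_smoothing}
Let $\eta\in\G$. There are $M\ge2$, $K\ge1/\delta_M$ and $0<\varepsilon_0\le1/(3K)$ with the following property. Let $\zeta_\tau$ be a path in $\G$ with $\zeta_0=\eta$, whose stream function satisfies $|k|\le\varepsilon$ for some $0<\varepsilon\le\varepsilon_0$. Then
\[
 \nu\big(D(S_s\zeta_\tau)\big)\le M\qquad\text{for }\ 2K\varepsilon\le s\le3K\varepsilon,\quad 0\le\tau\le1 .
\]
\end{Prop}

The proof uses the geometry of the graph $L=\{(x,\varphi(x))\}\subset\T^2\times\T^2$ of a map $\varphi\in\G$, which we review first. Let $A$ be its second fundamental form, $H$ its mean curvature vector, and $\nabla_L,\Delta_L$ its covariant derivative and Laplacian. The induced metric is $I+D\varphi^\top D\varphi$, with area element $\nu\,dx$. So $1/\nu$ is the value of $dx_1\wedge dx_2$ on the oriented unit tangent plane.

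As $\det D\varphi=1$, the graph is Lagrangian: the isometry $\mathcal J(v,v')=(-Jv,Jv')$ exchanges its tangent and normal planes. Suppose that $\varphi$ varies with stream function $k$, and regard $k=k(y)$ as a function on $L$. The graph then moves with velocity $\mathcal J(0,\nabla k)$, whose normal part is
\[
 V=\mathcal J\nabla_Lk .
\]
Under a normal variation $V$ in a flat space, the unit tangent plane turns with speed $|\nabla^{\rm nor}V|$, where $\nabla^{\rm nor}$ is the normal connection. The metric changes by $-2\langle A,V\rangle$, and the normal part of the variation of $A$ is $(\nabla^{\rm nor})^2V+O(|A|^2|V|)$. Since $\mathcal J$ is parallel, along normal trajectories with parameter $\tau$ we obtain
\begin{equation}\label{variation}
 \Big|\partial_\tau\frac1\nu\Big|\le|\nabla_L^2k|,\qquad
 \big|\partial_\tau|A|\big|\le C\big(|\nabla_L^3k|+|A|^2|\nabla_Lk|\big),
\end{equation}
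with an absolute constant $C$.

The function $\theta(D\varphi)$ is the Lagrangian angle of $L$, and so $H=\mathcal J\nabla_L\theta$ by \cite{hl}. Thus the graphs of $S_s\varphi$ move by mean curvature. Let $\partial_s^{\rm nor}$ be the derivative along their normal trajectories. Wang's formula \cite{wang}, which is a local identity, reads
\begin{equation}\label{wang}
 (\partial_s^{\rm nor}-\Delta_L)\frac1\nu=\frac1\nu\big(2|A|^2-|H|^2\big)\ge0 .
\end{equation}
For a function $k(s,y)$ we have $\partial_s^{\rm nor}k=\partial_sk+dk(H)$ and $\Delta_Lk=a:D^2k+dk(H)$, because $a(F)=F(I+F^\top F)^{-1}F^\top$. The equation in Lemma \ref{lemma_deform}(i) is therefore the heat equation on the moving graph,
\begin{equation}\label{heat}
 (\partial_s^{\rm nor}-\Delta_L)k=0 .
\end{equation}

\begin{Lemma}\label{lemma_derivatives}
Let a closed surface in a flat four-dimensional torus move by mean curvature during a time interval of length $r^2/2$, with $|A|^2\le2/r^2$. Let $k$ solve \eqref{heat} with $|k|\le\varepsilon$. Then at the final time
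\[
 |\nabla_L^jk|\le C_0\,\varepsilon\,r^{-j},\qquad j=1,2,3,
\]
where $C_0$ is an absolute constant.
\end{Lemma}

\begin{proof}
By scaling we may assume that $r=\varepsilon=1$ and that the interval is $[0,1/2]$. The derivative estimates for mean curvature flow (see \cite{ab} for arbitrary codimension) bound each $|\nabla_L^jA|$ on $[1/4,1/2]$ by a constant depending only on $j$. Commuting derivatives in \eqref{heat}, we get on this interval
\[
 (\partial_s^{\rm nor}-\Delta_L)|\nabla_L^jk|^2\le-2|\nabla_L^{j+1}k|^2+C\sum_{i=1}^j|\nabla_L^ik|^2,\qquad 0\le j\le3 .
\]
Take $B_3=1$ and then $B_2,B_1,B_0$ successively large enough. Then $\sum_{j=0}^3B_j(s-\frac14)^j|\nabla_L^jk|^2$ is a subsolution. By the maximum principle it is at most $B_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_smoothing}]
Let $M/2$ and $Q_0$ be positive upper bounds for $\nu$ and $|A|$ on the graphs of $S_s\eta$, $0\le s\le1$. The constant $K$ will be chosen depending only on $M$. After that, $\varepsilon_0$ is chosen so that $3K\varepsilon_0\le1$ and $Q_0(3K\varepsilon_0)^{1/2}\le1/4$.

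By Lemma \ref{lemma_deform}(i) and \eqref{basic}, the path $\tau\mapsto S_s\zeta_\tau$ has a stream function $k^s$ which solves \eqref{heat} and satisfies $|k^s|\le\varepsilon$. Let $Q(s,\tau)$ be the maximum of $|A|$ on the graph of $S_s\zeta_\tau$, and put
\[
 q(\tau)=\max_{K\varepsilon\tau\le s\le3K\varepsilon}(s-K\varepsilon\tau)^{1/2}\,Q(s,\tau).
\]
This function is continuous and $q(0)\le1/4$. We claim that $q\le1$ on $[0,1]$.

Assume that $q\le1$ on $[0,\tau_*]$. Let $\tau\le\tau_*$, $K\varepsilon\tau<s\le3K\varepsilon$ and $r^2=s-K\varepsilon\tau$. Then $Q(\cdot,\tau)^2\le2/r^2$ on $[s-r^2/2,s]$. Lemma \ref{lemma_derivatives} and \eqref{variation} give
\begin{equation}\label{tau_bounds}
 \Big|\partial_\tau\frac1\nu\Big|\le\frac{C_0\,\varepsilon}{s-K\varepsilon\tau},\qquad
 \big|\partial_\tau|A|\big|\le\frac{C_1\,\varepsilon}{(s-K\varepsilon\tau)^{3/2}},
\end{equation}
with an absolute constant $C_1$. Fix $s\in(K\varepsilon\tau_*,3K\varepsilon]$ and integrate the second inequality over $0\le\tau\le\tau_*$ along normal trajectories. This yields
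\[
 Q(s,\tau_*)\le Q_0+\frac{2C_1}{K}(s-K\varepsilon\tau_*)^{-1/2}.
\]
If $K\ge8C_1$, it follows that $q(\tau_*)\le1/2$. By continuity the claim holds.

Hence \eqref{tau_bounds} is valid for all $\tau\in[0,1]$ when $2K\varepsilon\le s\le3K\varepsilon$. For these $s$ the first inequality gives $1/\nu\ge2/M-C_0/K$. It remains to take $K=\max(8C_1,\,C_0M,\,1/\delta_M)$.
\end{proof}

\chapter{Applications}\label{ch_appl}

\section{Proof of Theorem \ref{th_hofer}}

Fix $\eta\in\G$. The curve $s\mapsto S_s\eta$, $0\le s\le1$, is smooth, so its speed in both metrics is bounded by some $c=c(\eta)$. In particular $E(\eta)^{1/2}\le E(S_s\eta)^{1/2}+cs$. Thus
\begin{equation}\label{eta_moves}
 \rho(\eta,S_s\eta)\le cs,\qquad E(\eta)\le E(S_s\eta)+2c\,E(\eta)^{1/2}s\qquad(0\le s\le1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th_hofer}]
Take $M,K,\varepsilon_0$ from Proposition \ref{prop_smoothing}. If $\rho(\eta,\zeta)\ge\varepsilon_0$, the estimate holds with the constant $E(\eta)/\varepsilon_0$. So let $\rho(\eta,\zeta)<\varepsilon\le\varepsilon_0$. After a reparametrization we find a path $\zeta_\tau$ from $\eta$ to $\zeta$ whose stream function satisfies $|k|\le\varepsilon$. As before, $k^s$ denotes the stream function of $\tau\mapsto S_s\zeta_\tau$, so that $|k^s|\le\varepsilon$.

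Let $\varphi_t$ be any path in $\G$ from $\id$ to $\zeta$. We deform it in two steps. First put $\psi_t=S_{2K\varepsilon}\varphi_t$. This path joins $\id$ to $S_{2K\varepsilon}\zeta$, and $\Ac[\psi]\le\Ac[\varphi]$ by Lemma \ref{lemma_deform}(i) and \eqref{bernstein}.

In the second step we steer the endpoint along the curve
\[
 \gamma_s=S_{2K\varepsilon+s}\,\zeta_{\tau(s)},\qquad\tau(s)=1-\frac{s}{K\varepsilon},\qquad0\le s\le K\varepsilon ,
\]
which runs from $\psi_1$ to $S_{3K\varepsilon}\eta$. By the chain rule its stream function is $(\theta(D\gamma_s)+g(s))\circ\gamma_s^{-1}$, where
\[
 g(s)=-\frac1{K\varepsilon}\,k^{2K\varepsilon+s}(\tau(s))\circ\gamma_s,\qquad|g|\le\frac1K\le\delta_M .
\]
By Proposition \ref{prop_smoothing} we have $b(\nu(D\gamma_s))=1$. So $\gamma_s$ solves \eqref{parabolic} with the control $g$.

Let $\psi^s_t$ solve \eqref{parabolic} with initial value $\psi_t$ and control $tg$. By uniqueness, $\psi^s_0=\id$ and $\psi^s_1=\gamma_s$. Lemma \ref{lemma_deform}(ii) now gives
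\[
 E(S_{3K\varepsilon}\eta)\le\Ac[\psi^{K\varepsilon}]\le\Ac[\varphi]+K\varepsilon .
\]
Take the infimum over $\varphi$ and use \eqref{eta_moves}. We arrive at
\[
 E(\eta)\le E(\zeta)+\big(1+6c\,E(\eta)^{1/2}\big)K\varepsilon ,
\]
and we let $\varepsilon$ decrease to $\rho(\eta,\zeta)$.
\end{proof}

We will apply the theorem in the following form, in which the competitor $f$ is not subject to any endpoint condition.

\begin{Coro}\label{coro_penalty}
For $\eta\in\G$ there is $\Lambda\ge1$ with the following property. Let $h$ be the stream function of a path in $\G$ from $\id$ to $\eta$, and let $h^s$ be as in Lemma \ref{lemma_deform}(i). Then for $0\le s\le1$ and $f\in L^2(0,1;H^1(\T^2))$
\[
 E(\eta)\le\int_0^1\Big(\|\nabla f(t)\|_2^2+\Lambda\|f(t)-h^s(t)\|_\infty\Big)dt+\Lambda s .
\]
\end{Coro}

\begin{proof}
Let $f$ be smooth, and let $\zeta$ be the endpoint of the path it generates. Then $E(\zeta)\le\int\|\nabla f\|_2^2\,dt$. The path generated by $h^s$ ends at $S_s\eta$, so Lemma \ref{lemma_composition} and \eqref{eta_moves} give $\rho(\eta,\zeta)\le\int\|f-h^s\|_\infty\,dt+cs$. Now apply Theorem \ref{th_hofer}.

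For general $f$, extend $f-h^s$ by zero to $t\in\R$ and mollify it in $(t,y)$. The mollifications converge in $L^2_tH^1$, and their $L^1_tL^\infty$ norms do not exceed that of $f-h^s$.
\end{proof}

\section{Proof of Theorem \ref{th_main}}

We first treat a target $\eta\in\G$. Let $\varphi^n$ be paths in $\G$ from $\id$ to $\eta$ with
\[
 \Ac[\varphi^n]\le E(\eta)+\varepsilon_n,\qquad 0<\varepsilon_n\le1,\quad\varepsilon_n\to0 .
\]
Their velocities are $u_n=\nabla^\perp h_n$, where $h_n(t)$ has mean zero. The deformed stream functions of Lemma \ref{lemma_deform}(i) are denoted by $h_n^s$, and $\Lambda$ is the constant of Corollary \ref{coro_penalty}. The proof is divided into two propositions.

\begin{Prop}\label{prop_strong}
A subsequence of $u_n$ converges strongly in $L^2((0,1)\times\T^2)$. The limit $u=\nabla^\perp h$ solves \eqref{E}, and $\|u(t)\|_2^2=E(\eta)$ for almost every $t$.
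\end{Prop}

\begin{proof}
We begin with the high spatial frequencies. Put $c_n(\xi)=\int_0^1|\xi|^2|\hat h_n(t,\xi)|^2dt$, so that $\sum_\xi c_n(\xi)\to E(\eta)$. Pass to a subsequence with $c_n(\xi)\to c(\xi)$ for every $\xi$. By Fatou's lemma $\sum c(\xi)\le E(\eta)$. Corollary \ref{coro_penalty} with $s=r^2$ and $f=P_rh_n$, combined with Lemma \ref{lemma_frequency}, gives
\[
 E(\eta)\le\sum_{|\xi|\le1/r}c_n(\xi)+C\Lambda\Big(\sum_\xi w(r|\xi|)\,c_n(\xi)\Big)^{1/2}+\Lambda r^2 .
\]
Since $w$ vanishes at infinity, we may let $n\to\infty$ for fixed $r$, which replaces $c_n$ by $c$. Then let $r\to0$. As $w\le1$ and $w(x)\to0$ for $x\to0$, the middle term tends to zero by dominated convergence. Therefore $\sum c(\xi)=E(\eta)$, and this implies
\begin{equation}\label{tails}
 \lim_{r\to0}\ \lim_{n\to\infty}\int_0^1\|u_n-P_ru_n\|_2^2\,dt=0 .
\end{equation}

Next we exclude oscillations in time. Let $X$ be a smooth divergence-free field of mean zero, with flow $\chi_\sigma$. Let $\alpha\in C_c^\infty(0,1)$ with $\|\alpha'\|_{L^2}\le1$, and note that $|\alpha|\le\|\alpha'\|_{L^2}$. The path $\chi_{\alpha(t)}\circ\varphi^n_t$ joins $\id$ to $\eta$. Its action is
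\[
 \int_0^1\!\!\int_{\T^2}\big|\alpha'\,X\circ\chi_\alpha+D\chi_\alpha\,u_n\big|^2=\Ac[\varphi^n]+2\ell_n(\alpha)+O\big(\|\alpha'\|_{L^2}^2\big),
\]
uniformly in $n$, where
\[
 \ell_n(\alpha)=\int_0^1(\alpha'U_n+\alpha W_n)\,dt,\qquad U_n=\int_{\T^2}u_n\cdot X,\qquad W_n=\int_{\T^2}(u_n\otimes u_n):DX .
\]
This action is at least $\Ac[\varphi^n]-\varepsilon_n$. Using both signs of $\alpha$, normalized by $\|\alpha'\|_{L^2}=\varepsilon_n^{1/2}$, we obtain
\begin{equation}\label{almost_euler}
 |\ell_n(\alpha)|\le C_X\,\varepsilon_n^{1/2}\,\|\alpha'\|_{L^2}\qquad\text{for all }\alpha\in C_c^\infty(0,1).
\end{equation}
Thus the distance in $L^2(0,1)$ from $U_n(t)-\int_0^tW_n$ to the constants tends to zero. The $U_n$ are bounded in $L^2(0,1)$. The $W_n$ are bounded in $L^1(0,1)$, so their primitives are precompact in $L^2(0,1)$. Hence $(U_n)$ is precompact in $L^2(0,1)$. This applies to each Fourier mode of $u_n$, and together with \eqref{tails} it gives strong convergence of a subsequence.

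Passing to the limit in \eqref{almost_euler} yields the weak form of \eqref{E}. For constant test fields $X$ it holds because $u$ has mean zero. Finally, each $\varphi^n$ has length at least $E(\eta)^{1/2}$. In the limit
\[
 E(\eta)\le\Big(\int_0^1\|u\|_2\,dt\Big)^2\le\int_0^1\|u\|_2^2\,dt=E(\eta),
\]
and equality forces $\|u(t)\|_2$ to be constant almost everywhere.
\end{proof}

\begin{Prop}\label{prop_bv}
The limit satisfies $\|\Delta h(t)\|_{\mathcal M}\le\Lambda$ for almost every $t$, and
\[
 \int_0^1\|D^2h(t)\|_{\mathcal M}^2\,dt\le9\Lambda^2 .
\]
\end{Prop}

\begin{proof}
Let $f_n^s(t)$ be the minimizer in \eqref{penalized} for $h_n^s(t)$. With $a$ the coefficient in the equation for $h_n^s(t)$, put
\[
 \sigma_n(s)=\int_0^1\|f_n^s-h_n^s\|_\infty\,dt,\qquad I_n(s)=\int_0^1\!\!\int_{\T^2}a:(D^2f_n^s)^2\,dy\,dt .
\]
The penalty in \eqref{penalized} is twice the one in Corollary \ref{coro_penalty}. That corollary and \eqref{penalized_decay} therefore give, for $0\le s\le1$,
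\[
 E(\eta)+\Lambda\sigma_n(s)-\Lambda s\le\int_0^1\En\big(h_n^s(t)\big)\,dt\le E(\eta)+\varepsilon_n-2\int_0^sI_n .
\]
For $s\le\varepsilon_n$ we conclude that $\Lambda\sigma_n(s)+2\int_0^sI_n\le2\Lambda\varepsilon_n$. So there is $s_n\in[0,\varepsilon_n]$ with
\[
 I_n(s_n)\le\Lambda,\qquad\sigma_n(s_n)\le2\varepsilon_n .
\]
Write $f_n=f_n^{s_n}$. Lemma \ref{lemma_penalized} gives $\|\Delta f_n(t)\|_1\le\Lambda$, and then \eqref{pointwise} gives
\[
 \Big(\int_0^1\|D^2f_n(t)\|_1^2\,dt\Big)^{1/2}\le\Lambda+2I_n(s_n)^{1/2}\le3\Lambda .
\]
Now $f_n-h_n^{s_n}\to0$ in $L^1_tL^\infty$, and $h_n^{s_n}-h_n\to0$ in $L^2$ by \eqref{basic}. Hence $f_n\to h$ in $L^1((0,1)\times\T^2)$. Along a subsequence, $f_n(t)\to h(t)$ in $L^1(\T^2)$ for almost every $t$. Both bounds pass to the limit by lower semicontinuity of the total mass and Fatou's lemma.
\end{proof}

For the flow map we use the following form of Ambrosio's theorem.

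\begin{Th}[\cite{ambrosio}, see also \cite{ac}]\label{th_ambrosio}
Let $u\in L^1(0,1;BV(\T^2))$ be divergence-free. Up to null sets there is a unique family of measure-preserving maps $\varphi_t$ such that, for almost every $x$, the curve $t\mapsto\varphi_t(x)$ is an absolutely continuous solution of \eqref{flow}. If smooth divergence-free fields converge to $u$ in $L^1((0,1)\times\T^2)$, then their flows converge to $\varphi_t$ in measure, uniformly in $t$.
\end{Th}

\begin{proof}[Proof of Theorem \ref{th_main}]
Let $\eta\in\mathcal D_\mu(\T^2)$ be arbitrary, and write $\varphi^n_t=\psi^n_t+m_n(t)$ as in \eqref{splitting}. The paths $\psi^n$ have a common endpoint $\eta_0\in\G$, and the $m_n(1)$ lie in a fixed coset of $\Z^2$. The two terms of \eqref{splitting} can be minimized independently. Hence $\psi^n$ is a minimizing sequence for $\eta_0$. Along a subsequence, $\dot m_n\to m_*$ in $L^2(0,1)$, where $m_*$ is a shortest vector of the coset, and $E(\eta)=E(\eta_0)+|m_*|^2$.

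By Proposition \ref{prop_strong} we may assume that the velocities $v_n$ of $\psi^n$ converge strongly to some $v$. The velocities of $\varphi^n$ are $\dot m_n(t)+v_n(t,y-m_n(t))$, and they converge strongly to
\[
 u(t,y)=m_*+v(t,y-tm_*).
\]
This is a Galilean transform of $v$. So (i) follows from Proposition \ref{prop_strong} and (ii) from Proposition \ref{prop_bv}.

By (ii), Theorem \ref{th_ambrosio} applies. It provides the flow $\varphi_t$ and the convergence $\varphi_t^n\to\varphi_t$. Applied backwards from time $t$, it shows that the maps $(\varphi_t^n)^{-1}$ converge in measure as well. Composition of measure-preserving maps is continuous for convergence in measure, so their limit is a two-sided inverse of $\varphi_t$ almost everywhere. Since $\varphi_1^n=\eta$ for all $n$, we have $\varphi_1=\eta$. Finally $\Ac[\varphi]=\int_0^1\|u\|_2^2\,dt=E(\eta)$.
\end{proof}

\appendix
\chapter{Integration of the parabolic flow}\label{app}

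Here we prove Proposition \ref{prop_global}. For the standard facts on parabolic equations we refer to \cite{lieberman}. Put $\tilde a=a+g\,b'e$. By Lemma \ref{lemma_angle} and \eqref{small_control},
\begin{equation}\label{atilde}
 \tr\tilde a=1,\qquad\tilde a\ge\tfrac34\,\nu^{-2}I .
\end{equation}

\begin{Lemma}\label{lemma_local}
Equation \eqref{parabolic} has a unique smooth solution for a short time, and this solution depends smoothly on parameters.
\end{Lemma}

\begin{proof}
We use generating functions (cf.\ \cite{ms}). A periodic function $v$ which is small in $C^2$ defines an area-preserving map $\chi_v$ by
\[
 \chi_v\big(z-\tfrac12\nabla^\perp v(z)\big)=z+\tfrac12\nabla^\perp v(z).
\]
If $v$ depends on $s$, differentiation shows that $s\mapsto\chi_{v(s)}$ has the stream function whose value at $z+\frac12\nabla^\perp v(z)$ is $\partial_sv(z)$. Conversely, every path in $\G$ starting at $\id$ has this form for small $s$.

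Let $\varphi^0$ be the initial value. For $\varphi=\chi_v\circ\varphi^0$, equation \eqref{parabolic} is thus equivalent to the scalar equation
\[
 \partial_sv(z)=\theta(F)+g(s,x)\,b(\nu(F)),\qquad v|_{s=0}=0,
\]
where
\[
 x=(\varphi^0)^{-1}\big(z-\tfrac12\nabla^\perp v\big),\qquad F=\big(I+\tfrac12JD^2v\big)\big(I-\tfrac12JD^2v\big)^{-1}D\varphi^0(x).
\]
At $v=0$ the derivative of the right-hand side with respect to $D^2v$ is $\tilde a>0$. The local theory of smooth strictly parabolic equations on a closed manifold gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_global}]
Let $\varphi$ be a smooth solution on $[0,s_*)$ with $s_*\le T$. By Lemma \ref{lemma_local} it suffices to bound all derivatives of $\varphi$ uniformly in $s<s_*$. The constants below may depend on $g$, $M$, $T$ and the initial value.

\emph{First derivatives.} On the open set $\{\nu>2M\}$ we have $\Theta=\theta$, so there the graph moves by mean curvature and \eqref{wang} holds. By the maximum principle, $\nu$ is bounded by the larger of $2M$ and its initial maximum. Thus $\varphi$ and $\varphi^{-1}$ are uniformly Lipschitz. As $\varphi-\id$ has mean zero, it is bounded too.

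\emph{The stream function.} Let $\Psi=\Theta\circ\varphi^{-1}$. Since $\nabla^\perp\Psi\cdot\nabla\Psi=0$, we have $\partial_s\Theta=(\partial_s\Psi)\circ\varphi$. Lemma \ref{lemma_angle} gives
\begin{equation}\label{psi_eq}
 \big(\partial_s-\tfrac12\Delta\big)\Psi=\big(\tilde a-\tfrac12I\big):D^2\Psi+b\,\partial_sg,
\end{equation}
with coefficients evaluated at $\varphi^{-1}(y)$. By \eqref{atilde} the matrix $\tilde a-\frac12I$ is trace-free, with norm at most $\kappa/\sqrt2$ for some $\kappa<1$.

We argue as in the Cordes theory. Consider the operator which sends the source of the heat equation $\partial_s-\frac12\Delta$, with zero initial value, to the trace-free part of the Hessian of the solution. By the Fourier transform its norm on $L^2$ is at most $\sqrt2$. It is also bounded on $L^4$. By interpolation its norm on $L^p$ is less than $\sqrt2/\kappa$ for $p>2$ close to $2$. So the first term on the right of \eqref{psi_eq} can be absorbed, and $D^2\Psi$ and $\partial_s\Psi$ lie in $L^p((0,s_*)\times\T^2)$. From
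\[
 \frac{d}{ds}\|\nabla\Psi\|_p^p\le C\|\nabla\Psi\|_p^{p-2}\,\|D^2\Psi\|_p\,\|\partial_s\Psi\|_p
\]
we see that $\|\nabla\Psi\|_p$, and hence $\|\nabla\Theta\|_p$, is bounded uniformly in $s$.

\emph{Second derivatives.} In complex notation let $\alpha=\partial_z\varphi$ and $\beta=\partial_{\bar z}\varphi$. Then $|\alpha|^2-|\beta|^2=1$ and $2\alpha=\nu e^{i\theta}$. The definition of $\Theta$ becomes
\begin{equation}\label{beltrami}
 \alpha=\frac\nu2\exp\big(i\Theta-ig\,b(\nu)\big),\qquad\nu=2\sqrt{1+|\beta|^2}.
\end{equation}
The derivative of the right-hand side with respect to $\beta$ has squared operator norm
\[
 \big(1-4\nu^{-2}\big)\big(1+(\nu g\,b')^2\big).
\]
For $\nu\le2M$ this is at most $(1-M^{-2})(1+16\delta_M^2)<1$. For larger $\nu$ it equals $1-4\nu^{-2}$, and $\nu$ is bounded. Differentiating \eqref{beltrami} therefore gives a uniformly elliptic linear Beltrami system for $\partial_j\varphi$. In particular, for some $\kappa'<1$,
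\[
 |\partial_j\alpha|\le\kappa'|\partial_j\beta|+C(1+|\nabla\Theta|).
\]
As $\partial_j\varphi$ is periodic, the $L^p$ bound for the Beurling transform gives $\|\partial_j\beta\|_p\le C_p\|\partial_j\alpha\|_p$, with $C_p\to1$ as $p\to2$. After decreasing $p>2$ so that $\kappa'C_p<1$, we find that $\varphi-\id$ is bounded in $W^{2,p}$.

\emph{Higher derivatives.} Since $\partial_s\varphi$ is bounded in $L^p$, interpolation shows that $D\varphi$ is uniformly H\"older continuous in $(s,x)$, say with exponent $\gamma$. Suppose that $D\varphi$ is bounded in $C^{j,\gamma}$. The Schauder estimates for \eqref{psi_eq} then bound $\Psi$ in $C^{j+2,\gamma}$, and hence $\Theta$ in $C^{j+1,\gamma}$. The elliptic Schauder estimates for the Beltrami system bound $D\varphi$ in $C^{j+1,\gamma}$. By induction all spatial derivatives are bounded, and \eqref{parabolic} bounds the derivatives in $s$. So $\varphi$ extends smoothly to $s_*$, and beyond it if $s_*<T$. Smooth dependence on parameters follows by applying Lemma \ref{lemma_local} on finitely many subintervals.
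\end{proof}

\end{document}
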